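\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Super-roughness of Nonintersecting Directed Polymers in White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
\itshape incerto tempore ferme\\ incertisque locis spatio depellere paulum

\smallskip
\upshape ``At no fixed time and in no fixed place, they swerve a little.''

{\small Lucretius, \emph{De rerum natura} II.218--219}
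\end{center}

\begin{abstract}
We prove that a positive density of nonintersecting directed polymers in
space--time white noise is super-rough. On a cylinder of circumference $L$, at
every density and every positive noise strength, the variance of the height
function is at least a constant times $\log^2L$, whereas without noise it is of
order $\log L$. This is the lower bound in the prediction of Cardy--Ostlund and
Toner--DiVincenzo, for the planar vortex glass at positive temperature.

The proof treats the disorder as the initial condition of an integrable flow,
whose tau function is the path integral of the polymers pulled against a pin.
The flow preserves white noise and satisfies a restart identity. As a result, the
height variance is bounded below by a mean density near the pin, which we
compute from a variational problem.
\end{abstract}
\tableofcontents

\section{Nonintersecting polymers and the pinned path integral}

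We consider $N$ directed polymers which may not meet, on a cylinder with time
$y\in\R$ and position $r\in\R/L\Z$. Each is a Brownian motion with generator
$\partial_r^2$, and all of them move in the same Gaussian potential $V$,
\[
 \E\,V(y,r)V(y',r')=\gamma\,\delta_0(y-y')\,\delta_0(r-r'),\qquad\gamma>0 .
\]
We lift the positions to $\cA=\{x_1<\dots<x_N<x_1+L\}$, set $x_{i+N}=x_i+L$, and
write $\Sigma x=x_1+\dots+x_N$. Configurations on the circle are represented by
$\cA_0=\{0<x_1<\dots<x_N<L\}$. The partition function is
\begin{equation}\label{eq:Z}
 Z_{a,b}(x,x')=p_{b-a}(x,x')\,\mathbf E_{x,x'}\Bigl[:\!\exp\Bigl\{-\sum_{i=1}^N\int_a^bV(y,x_i(y))\,dy\Bigr\}\!:\Bigr].
\end{equation}
Here $p$ is the Dirichlet heat kernel of $\cA$, $\mathbf E_{x,x'}$ is the
expectation for bridges staying in $\cA$, and the colons denote the Wick
normalization (Appendix~\ref{app:Z}).

We give the polymers a drift $q$ by the additional weight
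$e^{q(\Sigma x(b)-\Sigma x(a))}$, and prescribe their endpoints on the circle
only. As $a\to-\infty$ and $b\to\infty$, their law converges almost surely to a
Gibbs state $\langle\cdot\rangle_q$ which does not depend on the endpoints
(Proposition~\ref{prop:gibbs}). Its marginal at time $y$ has density proportional
to $\Psi^-_{q,y}\Psi^+_{q,y}$, where $\Psi^-$ is determined by the past and
$\Psi^+$ by the future. We write $\langle\cdot\rangle=\langle\cdot\rangle_0$, and
reserve $\E$ for the average over $V$.

The height function of a configuration is
\[
 h_r(x)=\frac1L\sum_{i=1}^N\{x_i-r\},\qquad\text{where }\{t\}\in[0,L),\quad\{t\}=t\bmod L .
\]
Thus $h_r-h_0$ is the number of polymers in $(0,r]$, minus its mean $Nr/L$.
Observables are taken at time $0$ unless a time is shown. For $\xi=2\pi j/L$, let
$\mathcal S(\xi)=\E|\langle\sum_ke^{-i\xi x_k}\rangle|^2$. By translation
invariance,
\begin{equation}\label{eq:parseval}
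 \E\langle h_r-h_0\rangle^2=\sum_{j\ge1}\frac{1-\cos(2\pi jr/L)}{\pi^2j^2}\,\mathcal S(2\pi j/L).
\end{equation}

Our main tool is the \emph{pinned path integral}
\begin{equation}\label{eq:tau}
 \tau_{q,q'}(y,r)=\frac{\int_{\cA_0}e^{sh_r}\,\Psi^-_{q,y}\Psi^+_{q',y}\,dx}{\int_{\cA_0}\Psi^-_{q,y}\Psi^+_{q',y}\,dx},
 \qquad s=(q'-q)L .
\end{equation}
The corresponding \emph{pinned state} $\langle\cdot\rangle^{\rm pin}_{y,r}$ has
density proportional to $e^{sh_r}\Psi^-_{q,y}\Psi^+_{q',y}$ at time $y$. It
evolves forward as $\langle\cdot\rangle_{q'}$ and backward as
$\langle\cdot\rangle_q$. Label the polymers so that $x_0(y)<r<x_1(y)$. The factor
$e^{sh_r}$ then cancels the two drift weights at time $y$. So the polymers are
pulled at their distant ends, and $x_0$ is caught on a pin at $(y,r)$.

\begin{remark}[Comparison with the Airy path integral]
Quastel and Rodriguez \cite{QR} showed that the path integral $Z_V$ of the Airy
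line ensemble in a potential $V$ is a tau function: $-2\partial_r^2\log Z_V$
solves KP-II with initial data $V$. They also proved a restart identity, which
recovers a solution from the path integral of its earlier states. We take this
idea from their paper, and apply it with $V$ equal to the disorder. The Airy
ensemble is replaced by the pinned one, because the resulting flow has the polymer
density as its generator. The identities we need are proved below.
\end{remark}

\subsection{Main results}

\paragraph{Super-roughness.}
By Brownian scaling, the model depends only on $N$ and $\gamma L/N$, so there is
no loss in taking density one.

\begin{theorem}\label{thm:main}
There is a numerical constant $c>0$ such that the following holds. Let
$\gamma>0$, $A=\gamma^2/(\gamma+2\pi^2)^2$ and $N=L\ge L_0(\gamma)$. Then
\begin{align}
 \mathcal S(2\pi j/L)&\ge cA\,j\log L, &&1\le j\le L^c,\label{eq:main1}\\
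 \E\langle h_r-h_0\rangle^2&\ge c^3A\log^2L, &&L^{1-c/2}\le r\le L/2 .\label{eq:main2}
\end{align}
\end{theorem}

The total variance $\E\langle(h_r-h_0)^2\rangle$ is at least the left side of
\eqref{eq:main2}. For $\gamma=0$ the polymers at a fixed time form the circular
unitary ensemble, and the total variance is of order $\log L$.

The $\log^2$ law comes from the renormalization group analysis of Cardy and
Ostlund \cite{CO} and of Toner and DiVincenzo \cite{TD}, who called it
super-roughness. For lines in a random potential, the planar vortex glass, see
\cite{Kardar,HF,EK}. Simulations of random dimer models, which are lattice
versions of \eqref{eq:Z}, indicate that such lines are super-rough at all
temperatures \cite{ZLH,Perret}. Duits and Van Peski \cite{DVP} survey these
predictions, and prove results on the free energy and the turning points of a
dimer model with Gamma weights. Garban and Sep\'ulveda \cite{GS} prove a lower
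bound of order $\log L$ for a related surface at high temperature. We know of no
published proof of a $\log^2$ lower bound for lines or dimers in independent
disorder. We do not prove the matching upper bound, we do not identify the
constant, and we do not treat distances shorter than those in \eqref{eq:main2}.

\paragraph{The restart identity.}
The next three statements hold for all $N$, $L$ and $\gamma$.

\begin{theorem}\label{thm:restart}
Let $q,q',q''\in\R$.
\begin{enumerate}
\item[\textup{(i)}] $V-2\partial_r^2\log\tau_{q,q'}$ is a white noise with the same law as $V$.
\item[\textup{(ii)}] As a function of $r$ modulo additive constants,
$\log\tau_{q,q''}(0,r)-\log\tau_{q,q'}(0,r)$ has the law of $\log\tau_{q',q''}(0,r)$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{thm:restart} in Section~\ref{sec:restart} by way of a
lattice model. There the map in (i) is a binary Darboux transformation
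\cite{MS,Nimmo}, and its generator is a Hamiltonian flow of the kind studied by
Goncharov and Kenyon \cite{GK}. Part (i) is a relative of the Burke property
\cite{OY} and of the invariance of white noise for KdV \cite{QV}.

Let $C_s(\xi)=\E\langle\sum_i\cos\xi x_i\rangle^{\rm pin}_{0,0}$. By the shear
invariance of white noise, it depends on $q,q'$ only through $s$.

\begin{corollary}\label{cor:ineq}
For $s\ne0$ and $0\ne\xi\in(2\pi/L)\Z$,
\begin{equation}\label{eq:ineq}
 \mathcal S(\xi)\ge\frac{\gamma L}{s^2}\,C_s(\xi),
\end{equation}
with equality in the limit $s\to0$.
\end{corollary}

The left side of \eqref{eq:ineq} is a fluctuation and the right side is a mean. We
use the corollary at both ends of the range of $s$.

\paragraph{The free energy.}
The limit $s\to0$ determines
$\Lambda(N,L)=\lim_{t\to\infty}t^{-1}\E\log\int_{\cA_0}\int_{\cA}Z_{0,t}(x,x')\,dx'dx$.

\begin{proposition}\label{prop:kardar}
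Let $\rho$ be the one-point density of $\langle\cdot\rangle$. Then
\begin{equation}\label{eq:kardar}
 \E\int_0^L\rho^2\,dr=\frac{N^2}L+\frac{\gamma N}{12},\qquad
 \Lambda(N,L)=-\frac{\pi^2(N^3-N)}{3L^2}-\frac{\gamma N^2}{2L}-\frac{\gamma^2N}{48}.
\end{equation}
\end{proposition}

At positive density this is the formula found by Kardar \cite{Kardar,EK} with
replicas; see \cite{BGK} for one polymer and \cite{DLD} for two. For us it is an
input, and we include a short derivation. It says that the free energy per polymer
at spacing $\lambda$ is
\begin{equation}\label{eq:e}
 e(\lambda)=\frac{\pi^2}{3\lambda^2}+\frac\gamma{2\lambda}+\frac{\gamma^2}{48}.
\end{equation}
We put $u^2=2e''(1)=4\pi^2+2\gamma$.

\paragraph{The pinned polymers.}
When $s$ is nearly of order $L$, the pin deforms the polymers on an almost
macroscopic scale, and $C_s$ is given by a law of large numbers.

\begin{theorem}\label{thm:pin}
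There is a numerical constant $\delta\in(0,1/10)$ such that, for fixed $\gamma>0$
and $N=L\to\infty$, there is $s\in[L^{1-\delta},2L^{1-\delta}]$ with
\[
 C_s(\xi)\ge\frac{\gamma\,\xi s^2}{2\pi u^4}\Bigl(\log\frac1{\xi s}-o(\log L)\Bigr),
\]
uniformly for $\xi=2\pi j/L$ and $1\le j\le L^{\delta/2}$.
\end{theorem}

Here is the origin of the logarithm. The pin creates a strain of order $s/R$ at
distance $R$. To first order the change of density is odd in $r$, so it does not
contribute to $C_s$. The second order is driven by the square of the strain, whose
integral is $s^2$ times a logarithm. The coefficient vanishes for the free fermion
part of \eqref{eq:e}, and the term $\gamma/2\lambda$ makes it positive.
Theorem~\ref{thm:pin} is proved in Section~\ref{sec:pin}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\gamma^2/u^4=A/4$, Corollary~\ref{cor:ineq} and Theorem~\ref{thm:pin} give
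$\mathcal S(2\pi j/L)\ge(\delta/8-o(1))A\,j\log L$ for $j\le L^{\delta/2}$. This
is \eqref{eq:main1} with $c=\delta/10$. Insert it in \eqref{eq:parseval}, and use
$\sum_{j\le J}(1-\cos j\vartheta)/j\ge\log(J\vartheta)-C$ for $0<\vartheta\le\pi$.
This gives \eqref{eq:main2}, because $c<1/(2\pi^2)$.
\end{proof}

\begin{remark}[The amplitude]
This remark is heuristic. If Theorem~\ref{thm:pin} remained accurate down to
$s$ of order one, the variance of $2\pi(h_r-h_0)$ would be $\frac12A\log^2r$. In
terms of the reduced temperature $\mathsf t=1-2\pi/u$, we have
$\frac12A=2\mathsf t^2-2\mathsf t^3+\frac12\mathsf t^4$. The first two terms are
the two-loop prediction in \cite{Perret}.
\end{remark}

\section{The restart identity}\label{sec:restart}

\subsection{From Gamma weights to a Darboux flow}

Fix coprime integers $m$ and $n>N$, and weights $w_k(i)>0$ with period $m$ in $k$
and period $n$ in $i$. Consider the lattice heat equation and its adjoint,
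\begin{equation}\label{eq:lat}
 \psi_{k+1}(i)=w_k(i)\psi_k(i)+\psi_k(i-1),\qquad
 \psi^*_k(i)=w_k(i)\psi^*_{k+1}(i)+\psi^*_{k+1}(i+1).
\end{equation}
We say that $\psi$ has twist $z$ if $\psi(i+n)=z\psi(i)$, and that $\psi^*$ has
twist $z$ if $\psi^*(i+n)=z^{-1}\psi^*(i)$. On functions of twist $z$, $m$ steps
of the first equation define an $n\times n$ matrix $M(z)$.

To a drift $q$ we associate $z=(-1)^{N-1}e^{-qL}$. The entries of the exterior
power $\wedge^NM(z)$ then count $N$ nonintersecting paths with positive weights,
and this matrix is primitive. By the Perron--Frobenius theorem, $N$ eigenvalues of
$M(z)$ are strictly larger in modulus than the others. Their invariant subspace
and its dual give a row $\psi$ of $N$ solutions and a column $\psi^*$ of $N$
adjoint solutions, which we call \emph{leading}. We may take all their minors on
$x_1<\dots<x_N<x_1+n$ to be positive.

By \eqref{eq:lat}, any solution $\phi$ and adjoint solution $\phi^*$ have a
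\emph{potential} $\Omega$, defined up to a constant by
\begin{equation}\label{eq:pot}
 \Omega_k(i)-\Omega_k(i-1)=\phi_k^*(i)\phi_k(i),\qquad
 \Omega_k(i)-\Omega_{k+1}(i)=\phi_{k+1}^*(i+1)\phi_k(i).
\end{equation}
If their twists $z$ and $z'$ differ, exactly one potential is multiplied by $z/z'$
under $i\mapsto i+n$, namely
\[
 \Omega[\phi^*,\phi]_k(i)=(z/z'-1)^{-1}\sum_{j=i+1}^{i+n}\phi^*_k(j)\phi_k(j).
\]
Let $\psi$ be leading for $q$, let $\psi^*$ be leading for $q'\ne q$, and put
$\tau=\tau_{q,q'}[w]=\det\Omega[\psi^*,\psi]$. By the Cauchy--Binet formula, up to
a constant factor,
\begin{equation}\label{eq:CB}
 \tau_k(i)=\sum_{i<x_1<\dots<x_N\le i+n}\det\psi_k^*(x)\det\psi_k(x)>0 .
\end{equation}
This expression is smooth in $(q,q',w)$, also at $q'=q$. Define new weights
$\widetilde w=\mathcal D_{q,q'}w$ by
\begin{equation}\label{eq:D}
 \widetilde w_k(i)=w_k(i)\,\frac{\tau_k(i)\,\tau_{k+1}(i-1)}{\tau_k(i-1)\,\tau_{k+1}(i)} .
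\end{equation}
They are positive and periodic, and $\mathcal D_{q,q}$ is the identity.

\begin{proposition}\label{prop:lattice}
Up to a constant factor,
\begin{equation}\label{eq:latrestart}
 \tau_{q',q''}[\mathcal D_{q,q'}w]=\tau_{q,q''}[w]\big/\tau_{q,q'}[w].
\end{equation}
If the $mn$ weights are i.i.d.\ Gamma variables, then $\mathcal D_{q,q'}w$ has the
law of $w$.
\end{proposition}

\begin{proof}
By continuity we may assume that $q,q',q''$ are distinct. Write
$\Omega=\Omega[\psi^*,\psi]$.

\textit{The transformed solutions.} Let $\phi$ be a solution, let $\Omega^\phi$ be
any potential of $(\psi^*,\phi)$, and put $c=\Omega^{-1}\Omega^\phi$. We claim that
$\widetilde\phi=\phi-\psi c$ solves \eqref{eq:lat} with the weights $\widetilde w$.
Suppose that two lattice points $f,f'$ satisfy
$\Omega_{f'}-\Omega_f=\alpha\psi(v)$ and
$\Omega^\phi_{f'}-\Omega^\phi_f=\alpha\phi(v)$, for a column $\alpha$ and a lattice
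point $v$. Then
\[
 \Theta(v)=\det\begin{pmatrix}\Omega_f&\Omega_f^\phi\\ \psi(v)&\phi(v)\end{pmatrix}=\tau_f\bigl(\phi(v)-\psi(v)c_f\bigr)
\]
is unchanged when $f$ is replaced by $f'$, and
\begin{equation}\label{eq:dc}
 c_{f'}-c_f=\operatorname{adj}(\Omega_{f'})\alpha\,\frac{\Theta(v)}{\tau_f\tau_{f'}}.
\end{equation}
For $v=(k,i)$ this applies to any two of $(k,i)$, $(k,i-1)$ and $(k+1,i)$, so
$\Theta(v)=\tau_v\widetilde\phi(v)$. Now take $f_1=(k+1,i)$, $f_2=(k,i-1)$,
$f_3=(k+1,i-1)$ and $\alpha=\psi^*_{k+1}(i)\ne0$. Then
\[
 \Omega_{f_1}-\Omega_{f_3}=\alpha\psi_{k+1}(i),\quad
 \Omega_{f_1}-\Omega_{f_2}=w_k(i)\alpha\psi_k(i),\quad
 \Omega_{f_2}-\Omega_{f_3}=\alpha\psi_k(i-1).
\]
By Cramer's rule, $\operatorname{adj}(\Omega_{f_j})\alpha$ is the same nonzero
vector for $j=1,2,3$. Summing \eqref{eq:dc} around the triangle gives
\[
 \frac{\Theta(k+1,i)}{\tau_{f_1}\tau_{f_3}}=w_k(i)\frac{\Theta(k,i)}{\tau_{f_1}\tau_{f_2}}+\frac{\Theta(k,i-1)}{\tau_{f_2}\tau_{f_3}},
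\]
and multiplying by $\tau_{f_3}$ proves the claim.

\textit{The spectrum.} On a twist $\zeta\ne z,z'$, take
$\Omega^\phi=\Omega[\psi^*,\phi]$. The map $\phi_k\mapsto\widetilde\phi_k$ preserves
the twist and has period $m$ in $k$. It is injective: if $\widetilde\phi_k=0$, then
$c_k$ is constant by \eqref{eq:dc}, so $\phi_k=\psi_kc_k$ also has twist $z$ and
vanishes. Hence $\widetilde M(\zeta)$ and $M(\zeta)$ have the same eigenvalues, and
by continuity this holds for every $\zeta\ne0$.

\textit{The restart.} Taking $\phi=0$ and $\Omega^\phi=-I$ shows that
$\widetilde\psi=\psi\Omega^{-1}$ is a row of solutions for $\widetilde w$. It has
twist $z'$, and its multipliers under $k\mapsto k+m$ are the leading eigenvalues of
$M(z')$. Let $\chi^*$ be leading for $q''$, and put
\[
 \Gamma=\Omega[\chi^*,\psi]\,\Omega^{-1},\qquad
 \widetilde\chi^*_k(i)=\chi^*_k(i)-\Gamma_k(i-1)\psi_k^*(i).
\]
If $\Omega$ and $\Omega[\chi^*,\psi]$ change by $\alpha\psi(v)$ and
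$\alpha'\psi(v)$ from $f$ to $f'$, then
$\Gamma_{f'}-\Gamma_f=(\alpha'-\Gamma_f\alpha)\psi(v)\Omega_{f'}^{-1}$. With
$f'=v=(k,i)$, this shows that $\Gamma$ satisfies both relations \eqref{eq:pot} for
the pair $(\widetilde\chi^*,\widetilde\psi)$. Since $\widetilde\psi_k(i)\ne0$, the
compatibility of these relations is the adjoint equation for $\widetilde\chi^*$.
The twist and the multipliers of $\widetilde\chi^*$ are those of $\chi^*$. The
matrix $\Gamma=\Omega[\widetilde\chi^*,\widetilde\psi]$ is invertible, so both
families are linearly independent. They are therefore leading for $\widetilde w$,
at $q''$ and $q'$. Taking $\det\Gamma$ gives \eqref{eq:latrestart}.

\textit{The invariant measure.} By \eqref{eq:latrestart},
$\mathcal D_{q',q''}\mathcal D_{q,q'}=\mathcal D_{q,q''}$. So these maps are the
flow of the nonautonomous vector field $\partial_{q'}\mathcal D_{q,q'}|_{q'=q}$. At
$q'=q$, normalize $\sum_{i=1}^n\psi^*_k(i)\psi_k(i)=I$, and let
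$\nu_k(i)=\psi_k(i)\psi_k^*(i)$, the probability that a path occupies $(k,i)$.
Passing from $i-1$ to $i$ in \eqref{eq:CB} multiplies the terms in which $i$ is
occupied by $e^{(q'-q)L}$. Hence, in the variables $\log w$, the vector field is
$L(\nu_k(i)-\nu_{k+1}(i))$.

It conserves $\sum\log w$. It conserves $\sum w$, since by \eqref{eq:lat}
\[
 w_k(i)\bigl(\nu_k(i)-\nu_{k+1}(i)\bigr)=\psi_{k+1}(i)\psi^*_{k+1}(i+1)-\psi_k(i-1)\psi_k^*(i).
\]
Finally, let $H$ be the logarithm of the Perron eigenvalue, and let
\[
 P_k(i)=\partial H/\partial\log w_k(i)=w_k(i)\psi_k(i)\psi^*_{k+1}(i).
\]
By \eqref{eq:lat}, $\nu_{k+1}(i+1)-\nu_k(i)=P_k(i+1)-P_k(i)$. On the character
$a^kb^i$, the vector field is therefore $L(1-a)(b-1)/(ab-1)$ times $P$. Here $ab=1$
only for $a=b=1$, because $m$ and $n$ are coprime, and that component of the vector
field vanishes. The multiplier is purely imaginary. So the vector field is
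$J\nabla H$ with $J$ constant and antisymmetric, and it has divergence zero. It
therefore preserves every measure $\prod w^\kappa e^{-\kappa'w}\,d\log w$.
\end{proof}

\subsection{From the lattice to white noise}

\begin{proof}[Proof of Theorem~\ref{thm:restart}]
Fix $T_0\ge L^2$ and put $a=L/n$. Choose $m\equiv1\bmod2n$ with $ma^2/8\to T_0$ as
$n\to\infty$, and place $(k,i)$ at $(y,r)=(ka^2/8,\,a(i-k/2))$. Let the weights be
Gamma variables with mean $1$ and variance $\gamma a/2$. For $|k|<m/2$, couple
$1-w_k(i)$ by quantiles to the integral of $V$ over the corresponding cell. By the
central limit theorem, the two normalized variables differ by $o(1)$ in $L^2$. For
smooth $f$ supported in $|y|<T_0/2$, this gives
\begin{equation}\label{eq:noise}
 -\frac a2\sum_{k,i}f\cdot(\log w-\E\log w)\longrightarrow V(f)\quad\text{in }L^2 .
\end{equation}

This is the intermediate disorder scaling of \cite{AKQ,CSZ}. Divide each step of
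\eqref{eq:lat} by $2$. By the local limit theorem, the polynomial chaos series of
the one-path kernel converges in $L^2$ to the chaos series for the stochastic heat
equation. The Gaussian bounds on the terms allow summation over windings and
integration over both endpoints. So, for each base time $y$, the monodromy converges
in Hilbert--Schmidt norm, in probability and up to a scalar, to the twisted
propagator over one period of the $T_0$-periodic extension of $V$.

By the Karlin--McGregor formula on the circle \cite{HW}, which passes to white noise
as in \cite{OW}, the $N$th exterior power of the limit is conjugate to the operator
\eqref{eq:Zq}. By the proof of Proposition~\ref{prop:gibbs}, its leading eigenvalue
is simple and isolated. Thus the leading eigenfunctions converge in $L^2$. Apart
from a linear function of $r$ and a function of $y$, the logarithm of \eqref{eq:CB}
is bounded by $|s|N$. It converges in probability to the logarithm of
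\eqref{eq:tau}, formed with these eigenfunctions.

A step in $i$ is $a\partial_r+O(a^2)$, a step in $k$ is
$-\frac a2\partial_r+O(a^2)$, and a cell has area $a^3/8$. By \eqref{eq:D} and
summation by parts, the left side of \eqref{eq:noise} for $\widetilde w$ converges to
$V(f)-2\iint f_{rr}\log\tau_{q,q'}$. Proposition~\ref{prop:lattice} now gives (i)
and (ii) for the periodic problem. As $T_0\to\infty$, the normalized eigenfunctions
converge to $\Psi^\pm$ by Proposition~\ref{prop:gibbs}, and both identities in law
pass to the limit.
\end{proof}

\subsection{From the restart identity to the variance}

\begin{proof}[Proof of Corollary~\ref{cor:ineq}]
Write $F=\log\tau_{q,q'}$ and $\widehat F_s=\int_0^LF(0,r)e^{-i\xi r}dr$. We first
show that
\begin{equation}\label{eq:FC}
 \xi^2\,\E|\widehat F_s|^2=\gamma L\,C_s(\xi).
\end{equation}
Let $f=\chi(y)\cos\xi r$ with $\chi\in C_c^\infty$, and $F(f)=\iint Ff$. By
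Theorem~\ref{thm:restart}(i), $V(f)+2\xi^2F(f)$ and $V(f)$ have the same second
moment, so $\xi^2\E F(f)^2=-\E[V(f)F(f)]$. Replacing $V$ by $V+\lambda f$ adds
$\log\langle e^{-\lambda\sum_i\int f(y',x_i(y'))dy'}\rangle^{\rm pin}_{y,r}$ to
$F(y,r)$, up to a term independent of $r$. Gaussian integration by parts gives
\[
 \xi^2\,\E F(f)^2=\gamma\iint f(y,r)\,\E\Bigl\langle\sum_i\int f(y',x_i(y'))\,dy'\Bigr\rangle^{\rm pin}_{y,r}dr\,dy .
\]
Let $\chi$ tend to $\delta_0$. The field $F$ is bounded and stationary, hence
continuous in mean square. By translation invariance in $r$, the two sides tend to
$\frac12\xi^2\E|\widehat F_s|^2$ and $\frac12\gamma LC_s(\xi)$. This proves
\eqref{eq:FC}.

By Theorem~\ref{thm:restart}(ii) and shear invariance,
$\|\widehat F_{s+s'}\|_2\le\|\widehat F_s\|_2+\|\widehat F_{s'}\|_2$. Hence
$\|\widehat F_s\|_2\le k\|\widehat F_{s/k}\|_2$ for all $k\ge1$. As $s\to0$ with
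$q=0$, $F/s\to\langle h_r\rangle$ boundedly, because $\Psi^+$ is continuous in the
drift. Since $\partial_rh_r=\sum_i\delta_{x_i}-N/L$, we get
$\xi^2\E|\widehat F_s|^2/s^2\to\mathcal S(\xi)$. With \eqref{eq:FC}, this proves
both assertions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kardar}]
Let $\langle\cdot\rangle_*$ be the probability measure proportional to
$\Psi^-_{q,0}\Psi^+_{q',0}$, and $c_r=\sum_i\cos\xi(x_i-r)$. Then
\[
 C_s(\xi)=\E\,\frac1L\int_0^L\frac{\langle c_re^{sh_r}\rangle_*}{\langle e^{sh_r}\rangle_*}\,dr .
\]
Expand the ratio in cumulants, which we denote by semicolons. The term of order
zero integrates to zero. So does the term of order one, because
$\int_0^Lh_r(x)c_r(x')\,dr=\xi^{-1}\sum_{i,j}\sin\xi(x_j'-x_i)$ is antisymmetric in
$(x,x')$. The case of equality in Corollary~\ref{cor:ineq} therefore reads
\begin{equation}\label{eq:third}
 \mathcal S(\xi)=\frac{\gamma L}2\int\cos(\xi r)\,\kappa(dr),\qquad
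 \kappa=\E\Bigl\langle h_0;h_0;\sum_i\delta_{x_i}\Bigr\rangle .
\end{equation}
The signed measure $\kappa$ has total mass zero. Let
$G(r)=\E\langle h_0;h_0;h_r\rangle$. By translation invariance, the mean third
cumulant of $h_r-h_0$ is $3G(r)-3G(-r)=3\kappa((-r,r])$. It is also the mean third
cumulant of the number of polymers in $(0,r]$, which is $Nr/L+O(r^2)$ by the density
bound of Proposition~\ref{prop:gibbs}. Hence
$\int(1-|r|/a)_+\,d\kappa=Na/(6L)+O(a^2)$. Expand the tent in a Fourier series, use
\eqref{eq:third}, and let $a\downarrow0$. This gives
$L^{-1}\sum_{\xi\ne0}\mathcal S(\xi)=\gamma N/12$, which is the first formula by
Parseval's identity.

On the cylinder of length $t$, with one-point density $\rho_{t,y}$ at time $y$,
Gaussian integration by parts gives
$\partial_\gamma\E\log Z=-\frac12\int_0^t\E\|\rho_{t,y}\|_2^2\,dy$. The two end
intervals of length $L^2$ contribute $O(1)$, by Lemma~\ref{lem:moments} applied
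conditionally on the remaining noise. In between, the integrand is bounded, and far
from the ends it tends to $\E\|\rho\|_2^2$, by Proposition~\ref{prop:gibbs}. Now
integrate in $\gamma$ from $0$, where $-\Lambda$ is the free fermion energy
$(2\pi/L)^2\sum_{j=1}^N(j-\frac{N+1}2)^2$.
\end{proof}

\section{The pinned polymers}\label{sec:pin}

From now on $N=L$ is large, and
\[
 \varepsilon=L^{-\delta},\qquad T=\varepsilon^{-3}L,\qquad\xi=2\pi j/L\ \text{ with }\ 1\le j\le\varepsilon^{-1/2}.
\]
Constants $C,c$ may depend on $\gamma$. Let $\langle\cdot\rangle^D$ be the law of the
polymers on $[-T,T]$ with the flat endpoints $x_i(\pm T)=i-\frac12+D$, conditioned
on $x(0)\in\cA_0$. We interpolate linearly between the values
$x(i-\frac12,y)=x_i(y)$, to get a profile $x(m,y)$ with $m\in\R$.

Let $\mathcal C_D$ be the set of Lipschitz functions $X(m,y)$ on $\R\times[-T,T]$
such that
\[
 X(m+L,y)=X(m,y)+L,\qquad X_m>0,\qquad X(m,\pm T)=m+D,\qquad X(0,0)=0 .
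\]
With integrals in $m$ taken over one period, put
\[
 \cE(X)=\iint\Bigl(\tfrac14X_y^2+W(X_m)\Bigr)dm\,dy,\qquad W(\lambda)=e(\lambda)-e(1)-e'(1)(\lambda-1)\ge0,
\]
and $\cE_*=\inf_{\mathcal C_D}\cE$. Theorem~\ref{thm:pin} follows from the next two
propositions. In both, $D=sT/L$ with $\varepsilon L/2\le s\le3\varepsilon L$.

\begin{proposition}[Law of large numbers]\label{prop:lln}
If $\delta$ is a sufficiently small numerical constant, then, outside an event of
probability $e^{-L}$ under $\E\langle\cdot\rangle^D$, there is $X\in\mathcal C_D$ with
\[
 \cE(X)\le\cE_*+\varepsilon^4L^2,\qquad\int|x(m,0)-X(m,0)|\,dm\le\varepsilon^4L^2 .
\]
\end{proposition}

Proposition~\ref{prop:lln} is proved in Appendix~\ref{app:lln}.

\begin{proposition}\label{prop:var}
If $X\in\mathcal C_D$ and $\cE(X)\le\cE_*+\varepsilon^4L^2$, then, uniformly in $X$,
$s$ and $\xi$,
\[
 \int\cos\bigl(\xi X(m,0)\bigr)\,dm=\frac{\gamma\,\xi s^2}{2\pi u^4}\Bigl(\log\frac1{\xi s}+o(\log L)\Bigr).
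\]
\end{proposition}

\subsection{From the variational problem to the logarithm}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
\textit{Step 1: the linear approximation.} Let $R_0=Ks$, where $K$ is a large
constant. Let $\varphi_0$ be a smooth probability density on $[-R_0,0]$, rescaled
from a fixed one. Let $U$ be the solution, periodic in $m$, of
\[
 \tfrac12(U_{yy}+u^2U_{mm})=s'\varphi_0(m)\delta_0(y),\qquad U(m,\pm T)=D,
\]
where $s'$ is chosen so that $U(0,0)=0$. The mean of $U$ in $m$ is
$D-s'(T-|y|)/L$, and the other Fourier modes sum to $O(s'\log L)$. So
$s'=(1+o(1))s$. Put $\varrho=(m^2+u^2y^2)^{1/2}$ for $|m|\le L/2$. The Green
function of the cylinder gives
\begin{equation}\label{eq:U}
 |\nabla U|\le\frac{Cs}{R_0+\varrho}+\frac{Cs}L,\qquad
 \nabla U=\frac{s'}{\pi u}\nabla\log\varrho+O\Bigl(\frac{sR_0}{\varrho^2}+\frac sL\Bigr)\quad(\varrho\ge2R_0),
\end{equation}
and $|U_m|\le Cs/(R_0+\varrho)$. For large $K$ the gradient is small, and
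$X^0=m+U\in\mathcal C_D$.

Let $Y=X-X^0$, and let $\mathcal B$ be the integral of the nonnegative remainder
\[
 B=\tfrac14Y_y^2+W(X_m)-W(X_m^0)-W'(X_m^0)Y_m\ \ge\ \tfrac14Y_y^2+c\min(Y_m^2,|Y_m|).
\]
Since $W''(1)=u^2/2$, the equation for $U$ gives
\[
 \cE(X)-\cE(X^0)=\mathcal B-s'\int\varphi_0(m)Y(m,0)\,dm+\iint O(U_m^2)\,Y_m .
\]
The left side is at most $s^2$. On $[-R_0,0]$ we have $X(m,0)\le0$ and
$X^0(m,0)\ge-2R_0$, so the middle term is at least $-Cs^2$. The last term is at most
$\frac12\mathcal B+C\iint U_m^4\le\frac12\mathcal B+Cs^2$ in absolute value. Hence
\begin{equation}\label{eq:B}
 \mathcal B\le Cs^2 .
\end{equation}
The energy density of $X$ is at most $C(B+|\nabla U|^2)$. So its integral against
$e^{-|y|/L}$ is at most $Cs^2\log L$.

\textit{Step 2: the balance of momentum.} Let
$\chi(y)=\sinh(u\xi(T-|y|))/\sinh(u\xi T)$, so that $\chi\le e^{-u\xi|y|}$. For
$|t|\le\frac12$, the function $X^t=X+t\,\xi^{-1}\sin(\xi X)\chi$ lies in
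$\mathcal C_D$. Since $\lambda^2e''(\lambda)\le C(1+W(\lambda))$, Step 1 gives
$\partial_t^2\cE(X^t)\le CL^2$. As $X$ is a near minimizer,
$|\partial_t\cE(X^t)|\le C\varepsilon^2L^2\le Cs^2$ at $t=0$. With
$\varpi(\lambda)=\lambda e'(\lambda)$, this derivative is
\[
 \iint\tfrac12X_y\,\xi^{-1}\sin(\xi X)\chi'+\bigl(\tfrac12X_y^2+\varpi(X_m)\bigr)\cos(\xi X)\chi .
\]
Integrate the first term by parts in $y$, using
$\chi''=u^2\xi^2\chi-2u\xi\coth(u\xi T)\delta_0$. The boundary terms vanish because
$X$ is flat at $\pm T$. Also $\int X_m\cos(\xi X)\,dm=0$, and
$\varpi'(1)-\varpi(1)=u^2/2$. We obtain
\begin{equation}\label{eq:balance}
 \frac u\xi\coth(u\xi T)\int\cos(\xi X(m,0))\,dm=\iint\mathcal N(X)\cos(\xi X)\chi+O(s^2),
\end{equation}
where
\[
 \mathcal N(X)=\tfrac12X_y^2+\varpi(X_m)-\varpi(1)-\varpi'(1)(X_m-1).
\]
We have $\varpi''=-4\pi^2\lambda^{-4}-\gamma\lambda^{-3}$, so $|\varpi''|\le2W''$.
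Therefore $|\mathcal N(X)-\mathcal N(X^0)|\le CB+C|\nabla U|\sqrt B$. By
\eqref{eq:U} and \eqref{eq:B}, replacing $\mathcal N(X)$ by $\mathcal N(X^0)$ in
\eqref{eq:balance} makes an error $O(s^2\sqrt{\log L})$.

\textit{Step 3: the weight.} Let $R_1=1/(\xi\log L)$. By \eqref{eq:U}, the region
$\varrho\ge R_1$ contributes $O(s^2\log\log L)$. We show that $|X|\le CR_1$ for
$\varrho\le R_1$, so that $\cos(\xi X)\chi=1+o(1)$ there.

By Step 1, there is $y_0\in[0,L]$ with $\int W(X_m(m,y_0))\,dm\le Cs^2L^{-1}\log L$.
So $X(m,y_0)-m$ is within $Cs\sqrt{\log L}$ of a constant $c_*$. By the
Cauchy--Schwarz inequality, the average of $X$ over an $m$-interval of length $R_1$
varies by at most $Cs(L\log L/R_1)^{1/2}=o(R_1)$ for $|y|\le L$. Since $X$ is
increasing in $m$, it follows that $|X-m-c_*|\le R_1$ for $|y|\le L$. Finally
$X(0,0)=0$ gives $|c_*|\le R_1$.

\textit{Step 4: the logarithm.} We have
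$\mathcal N(X^0)=\frac12U_y^2+\frac12\varpi''(1)U_m^2+O(|U_m|^3)$. By \eqref{eq:U},
on $\varrho\le R_1$ the cubic term contributes $O(s^2)$, and
\[
 \iint U_m^2=\frac{s'^2}{\pi u^3}\log\frac{R_1}s+O(s^2),\qquad\iint U_y^2=u^2\iint U_m^2+O(s^2).
\]
The coefficient of $\iint U_m^2$ is therefore
\[
 \tfrac12u^2+\tfrac12\varpi''(1)=(2\pi^2+\gamma)-(2\pi^2+\tfrac12\gamma)=\tfrac12\gamma .
\]
Inserting this in \eqref{eq:balance} proves the proposition.
\end{proof}

\subsection{From flat endpoints to the pinned state}

\begin{lemma}\label{lem:com}
Let $t\ge1$, and let $R$ be a positive multiple of $L$. Under
$\E\langle\cdot\rangle_q$, the displacement $d=(\Sigma x(t)-\Sigma x(0))/N$
satisfies $|d-2qt|<2R$ with probability at least $1-Ct^3/(LR^4)$.
\end{lemma}

\begin{proof}
By shear invariance we may take $q=0$. Condition on the noise outside $[0,t]$, and
let
\[
 Z_\lambda=\int_{\cA_0}\int_{\cA}\Psi^-_{0,0}(x)\,e^{\lambda(\Sigma x'-\Sigma x)}Z_{0,t}(x,x')\,\Psi^+_{0,t}(x')\,dx'dx,\qquad\lambda=\pm\frac R{2t}.
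\]
The shear $r\mapsto r+2\lambda y$ translates time $t$ by $\pm R$, which does not
change $\Psi^+$. So $Z_\lambda$ has the conditional law of $e^{\lambda^2Nt}Z_0$. By
the Gaussian Poincar\'e inequality and \eqref{eq:kardar}, the mean conditional
variance of $\log Z_0$ is at most $\gamma t\,\E\|\rho\|_2^2\le CLt$. Hence
$\log\langle e^{\lambda Nd}\rangle\le2\lambda^2Nt$ outside an event of probability
$Ct^3/(LR^4)$. When this holds for both signs,
$\langle\one_{|d|\ge2R}\rangle\le2e^{-NR^2/2t}\le Ct^2/(LR^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pin}]
Take $q'=-q=s/2L$ in the pinned state, with $x(0)\in\cA_0$, and put
$D_\pm=sT/L\pm7L$. We claim that $x(T)$ and $x(-T)$ lie between the flat
configurations for $D_-$ and $D_+$, outside an event of annealed probability
$CT^3/L^5\le\varepsilon^2$.

In the same noise, take a sample of $\langle\cdot\rangle_{q'+1/T}$ that starts in
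$\cA_0$, and translate it by $L$. It lies above the pinned polymers at time $0$. It
also lies above them at time $t$, with probability tending to one as $t\to\infty$.
This follows from Lemma~\ref{lem:com} with $R\approx t^{9/10}$, since the future of
the pinned state is absolutely continuous with respect to
$\langle\cdot\rangle_{q'}$. By Lemma~\ref{lem:mono}, it dominates them
stochastically at time $T$. Lemma~\ref{lem:com} with $t=T$ and $R=L$ now gives the
upper bound on $x(T)$. The other three bounds are proved in the same way.

Given $x(\pm T)$, the pinned state is the bridge measure conditioned on
$x(0)\in\cA_0$. The functions $\sum_i\cos\xi x_i+\xi\Sigma x$ and $\xi\Sigma x$ are
increasing, and they are $O(\xi L^2)$ on $\cA_0$. With
$\mathsf m(D)=\E\langle\Sigma x(0)\rangle^D$, Lemma~\ref{lem:mono} gives
\[
 C_s(\xi)\ge\E\Bigl\langle\sum_i\cos\xi x_i\Bigr\rangle^{D_-}-\xi\bigl(\mathsf m(D_+)-\mathsf m(D_-)\bigr)-C\xi\varepsilon^2L^2 .
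\]
The function $\mathsf m$ is nondecreasing, with values in $[0,L^2]$. As $s$ ranges
over $[\varepsilon L,2\varepsilon L]$, there are $c\varepsilon^{-2}$ disjoint
intervals $[D_-,D_+]$. So for one value of $s$, which does not depend on $\xi$,
$\mathsf m(D_+)-\mathsf m(D_-)\le Cs^2$. Finally, $\sum_i\cos\xi x_i$ differs from
$\int\cos(\xi x(m,0))\,dm$ by at most $\xi L$. Propositions~\ref{prop:lln}
and~\ref{prop:var}, with $D=D_-=(1+o(1))sT/L$, complete the proof.
\end{proof}

\appendix
\numberwithin{equation}{section}

\section{Partition functions: moments, monotonicity, and uniqueness}\label{app:Z}

Let $\mu$ be a finite measure on $N$-tuples of paths. Let $I_\epsilon$ be the total
integral along the paths of a spatial mollification of $V$, made with a nonnegative
kernel. We put
\[
 Z[\mu]=Z^\gamma[\mu]=\lim_{\epsilon\to0}\int e^{-I_\epsilon-\frac12\E I_\epsilon^2}\,d\mu .
\]
For the measures used here the limit exists in $L^2$, by Lemma~\ref{lem:moments}.
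Its $k$th Wiener chaos kernel is, up to sign, the $k$-point space--time density
$\rho_k$ of $\mu$. For fixed endpoints in $\cA$, one gets the same limit by
normalizing each path separately, because the paths do not meet.

We use the following properties. $Z[\mu]$ is nonnegative and linear in $\mu$, and
its mean is the mass of $\mu$. Its law is unchanged when all paths are shifted by
the same smooth function of $y$. Averaging over the noise in a time interval
switches it off there, and so increases $\E\log Z$. Since the covariances are
nonnegative, $Z[\mu]\le Z[\mu_1]Z[\mu_2]$ when $\mu\le\mu_1\otimes\mu_2$. By Kahane's
inequality \cite{Kahane}, $\E\log Z$ does not decrease when periodic noise is
replaced by white noise on the line.

Write $\|Z\|_p=(\E Z^p)^{1/p}$ and $\|Z\|_0=e^{\E\log Z}$. The Ornstein--Uhlenbeck
operator $\mathsf P_a$ maps $Z^\gamma$ to $Z^{a^2\gamma}$. Borell's reverse
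hypercontractivity \cite{Borell} states that $\|\mathsf P_af\|_{p'}\ge\|f\|_p$ for
$f\ge0$, $p'<p<1$ and $a^2\le(1-p)/(1-p')$. Therefore
\begin{equation}\label{eq:RH}
 \|Z^\gamma\|_\theta\le\|Z^{(1-\theta)\gamma}\|_0\quad(0<\theta<1),\qquad
 \|Z^\gamma\|_{-\theta}\ge\|Z^{(1+\theta)\gamma}\|_0\quad(\theta>0).
\end{equation}
Since $(\sum Z_j)^\theta\le\sum Z_j^\theta$, the first inequality gives
\begin{equation}\label{eq:union}
 \E\log\sum_{j=1}^JZ_j^\gamma\le\max_j\E\log Z_j^{(1-\theta)\gamma}+\theta^{-1}\log J .
\end{equation}

\begin{lemma}\label{lem:moments}
Let $\mu$ be a probability measure on paths of duration $t$, on the line or on a
circle with $L^2\ge t$. Suppose that the center of mass is a Brownian motion or
bridge with generator $N^{-1}\partial^2$, independent of the relative coordinates.
Then $\E Z[\mu]^2\le Ce^{C\gamma^2N^5t}$, and for every event $G$,
\begin{equation}\label{eq:cheap}
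 \E\log Z[\one_G\mu]\ge3\log\mu(G)-C-C\gamma^2N^5t .
\end{equation}
All moments of $Z[\mu]$, of $1/Z[\mu]$, and of the Malliavin derivative of $Z[\mu]$
are bounded in terms of $\gamma$, $N$ and $t$.
\end{lemma}

\begin{proof}
Let $g_k$ be the $k$-point density of the center of mass. Then $\rho_k$ is a sum of
$N^k$ averages of translates of $g_k$, so $\|\rho_k\|_2\le N^k\|g_k\|_2$. Bound the
spatial integral of $g_k^2$ by the supremum of $g_k$, and integrate over ordered
times. This gives $\|g_k\|_2^2\le(C\sqrt{Nt})^k/\Gamma(\frac{k+1}2)$. Summing
$\gamma^k\|\rho_k\|_2^2$ proves the first bound. By H\"older's inequality,
$\|Z\|_{1/2}\ge(\E Z)^3/\E Z^2$, so \eqref{eq:cheap} follows from \eqref{eq:RH} with
$\theta=\frac12$. The last assertion follows from ordinary hypercontractivity and
the second inequality in \eqref{eq:RH}.
\end{proof}

\begin{lemma}\label{lem:mono}
Let $a<y<b$. The probability measure proportional to
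$Z_{a,y}(x^-,x)Z_{y,b}(x,x^+)\,dx$, on $\cA$ or on $\cA_0$, is stochastically
increasing in $(x^-,x^+)$.
\end{lemma}

\begin{proof}
The sets $\cA$ and $\cA_0$ are closed under coordinatewise maxima and minima. For
smooth noise, $Z(x,x')$ is a limit of integrals of products of Gaussian kernels,
indicators of $\cA$, and functions of one coordinate. These factors are
log-supermodular, and the property is preserved by products, by integration
\cite{KR}, and by limits. The continuous form of Holley's inequality \cite{KR} gives
the claim.
\end{proof}

\begin{proposition}\label{prop:gibbs}
Almost surely, the normalized forward and backward partition functions converge to
functions $\Psi^\pm_{q,y}$ which do not depend on the boundary data and are
continuous in $q$. Let $\Delta(x)=\prod_{i<j}\sin(\pi(x_j-x_i)/L)$. At distance at
least $L^2$ from the ends, and in the limit, the ratio of the supremum to the
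infimum of $\Psi^\pm/\Delta$ has bounded moments of all orders.
\end{proposition}

\begin{proof}
Take $t=L^2$ and $\mathsf M=Z_{0,t}/p_t$. The constraint $\cA$ involves only the
relative coordinates, so Lemma~\ref{lem:moments} applies to $\mathsf M$. Suppose that
two pairs of endpoints differ by at most $\epsilon$. The proof of
Lemma~\ref{lem:mono}, without noise and for several times at once, shows that one
bridge law lies between the translates of the other by $\pm\epsilon$. So the
relative coordinates can be coupled at mean distance $C\epsilon$ at each time. A
spatial translation of size $d$ changes $g_k$, in squared $L^2$ norm, by a fraction
at most $Ck(d^2/t_*)^{1/4}$, where $t_*$ is the smallest time increment. This factor
is integrable in the estimate of $\|g_k\|_2$. Hence $\mathsf M$ is H\"older
continuous of order $\frac14$ in $L^2$, and by hypercontractivity in every $L^p$.
The same holds for $1/\mathsf M$. By Kolmogorov's criterion, the suprema of
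$\mathsf M^{\pm1}$ on $\cA_0\times\cA_0$ have all moments.

Let $\sigma x=(x_2,\dots,x_{N+1})$. By shear invariance, the same bounds hold on
$\cA_0\times\sigma^j\cA_0$, uniformly in $j$. The kernel $p_t$ is a Gaussian in the
center of mass times the Dirichlet heat kernel of a simplex, which is comparable to
$\Delta(x)\Delta(x')$. Therefore the kernel on the circle,
\begin{equation}\label{eq:Zq}
 \sum_{j\in\Z}e^{q(\Sigma\sigma^jx'-\Sigma x)}Z_{0,t}(x,\sigma^jx'),\qquad x,x'\in\cA_0,
\end{equation}
lies between $\mathsf K^{-1}\Delta(x)\Delta(x')$ and $\mathsf K\Delta(x)\Delta(x')$,
locally uniformly in $q$, where $\mathsf K$ has all moments. This gives the last
assertion. By Birkhoff's theorem \cite{Birkhoff}, the kernel contracts Hilbert's
projective metric by the factor $\tanh\log\mathsf K<1$. These factors are i.i.d.\ over
consecutive time intervals, so their product tends to zero. This gives the
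convergence, locally uniformly in $q$.
\end{proof}

\section{Proof of Proposition~\ref{prop:lln}}\label{app:lln}

We compare the polymers with bundles of $\ell\approx L^{1/100}$ consecutive
polymers, whose free energy is known from \eqref{eq:kardar}. The scheme is that of a
variational principle such as \cite{CKP}. The polynomial rate comes from a
reflection argument of the kind used by Alexander \cite{Alexander}.

\subsection{The free energy of a bundle}

Put
\[
 t_0=\ell^{1/4},\qquad t_1=\ell^{-5},\qquad d_0=\ell^{7/8},\qquad d_1=\ell^{-9},\qquad\theta=\ell^{-1/8}.
\]
Let $Y(\lambda)$ be the partition function of $\ell$ nonintersecting paths on the
line during $[0,t_0]$, with the following conventions. The starting points are
integrated over $[0,\lambda\ell]$, and the ends are free. No path moves by more than
$d_0$. The noise is switched off during the first and last $t_1$ units of time.

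\begin{lemma}\label{lem:bundle}
Let $\ell$ be large and $\ell^{-1/100}\le\lambda\le\ell^{1/100}$. Locally uniformly
in $\gamma>0$:
\begin{enumerate}
\item[\textup{(i)}] $\E\log Y(\lambda)\le-\ell t_0(e(\lambda)-\ell^{-1/20})$.
\item[\textup{(ii)}] Let $x,x'$ be configurations in $(0,\lambda\ell)$ whose points
are at distance at least $d_1$ from each other and from the walls. For $t\ge1$, the
partition function from $x$ to $x'$ in this channel satisfies
$\E\log Z\ge-\ell t(e(\lambda)+\ell^{-1/20})-\ell^{20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing $\gamma$ by a factor $1+O(\theta)$, or $\lambda$ by $O(d_0/\ell)$, changes
$e(\lambda)$ by $o(\ell^{-1/20})$. Also $\theta^{-1}\ell\log\ell=o(\ell t_0\ell^{-1/20})$.
We make such changes without comment.

\textit{Connections.} Two $d_1$-separated configurations can be joined in time $t$ by
confining each path to a tube of radius $d_1/3$ about a straight segment. The tubes
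are disjoint. So \eqref{eq:cheap}, applied to each path, gives
\begin{equation}\label{eq:connect}
 \E\log Z(x,x')\ge-C\ell(1+t/d_1^2)-|x-x'|^2/4t .
\end{equation}

\textit{Separating the ends.} Let $\widehat p(x)$ be the probability that Brownian
motions from $x$ do not meet during time $t_1$, and move by at most $2d_0$ relative
to their center of mass. Then
$Y\le\iint\widehat p(x)\mathsf U(x,x')\widehat p(x')\,dx\,dx'$, where $\mathsf U$ is
the kernel on $[t_1,t_0-t_1]$ for paths in $[-d_0,\lambda\ell+d_0]$. Shift the $i$th
path by $3d_1(i-\frac{\ell+1}2)y/t_1$. This makes all final gaps at least $3d_1$, and
the Cameron--Martin exponent is $O(\ell^2d_0d_1/t_1)=o(1)$. Require also that the
center of mass moves by at most $1$, and restore the noise. By \eqref{eq:cheap}, the
resulting layer has $\E\log\ge\log\widehat p(x)-C$. Attach such a layer at both ends
of $\mathsf U$, and call the result $Y'$. By Jensen's inequality,
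$\E\log Y'\ge\E\log Y-C$. The paths of $Y'$ feel the noise at all times, have
$3d_1$-separated ends, and stay in $J=(-4d_0,\lambda\ell+4d_0)$.

\textit{Reflection.} Divide $J^\ell$ into cubes of side $d_1$. By \eqref{eq:union},
there are cubes $Q,Q'$ such that the part $Y'_{QQ'}$ of $Y'$ from $Q$ to $Q'$ has
$\E\log Y'_{QQ'}\ge\E\log Y-C\theta^{-1}\ell\log\ell$. Concatenate copies of
$Y'_{QQ'}$ and of its time reversal, joined by connections of duration $d_1^2$. By
Jensen's inequality and \eqref{eq:connect}, $k$ such blocks give a partition
function in the channel $J$ with
\begin{equation}\label{eq:glue}
 \E\log Z\ge k\bigl(\E\log Y-C\theta^{-1}\ell\log\ell\bigr).
\end{equation}
The channel embeds in the cylinder of circumference $|J|$. Letting $k\to\infty$ and
using \eqref{eq:kardar} for $\Lambda(\ell,|J|)$ proves (i).

\textit{The converse bound.} Cut the cylinder of circumference $\lambda\ell$ into
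blocks of duration $t_0$, separated by gaps of duration $t_1$. Switch off the noise
in the gaps and in the end layers of the blocks. The kernel across a gap is at most
$\ell^{C\ell}$. So $(t_0+t_1)\Lambda(\ell,\lambda\ell)$ is at most $C\ell\log\ell$
plus the mean logarithm of one block, with both ends integrated. The part of this
block in which some path moves by more than $d_0$ has mean at most
$e^{-c\ell^{3/2}}$, and $\ell^{3/2}\gg\ell t_0e(\lambda)$. By \eqref{eq:union} we may
discard it. By Kahane's inequality, the mean logarithm of the rest is at most
$\E\log Y$. Thus $\E\log Y\ge-\ell t_0(e(\lambda)+o(\ell^{-1/20}))$. Now use
\eqref{eq:glue} with $\lambda-8d_0/\ell$ in place of $\lambda$, and connect the ends
to $x$ and $x'$ by \eqref{eq:connect}, in times between $\frac12$ and $2t_0$. This
proves (ii).
\end{proof}

\subsection{Upper and lower bounds}

Divide the polymers into bundles of $\lfloor L^{1/100}\rfloor$ or
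$\lfloor L^{1/100}\rfloor+1$ consecutive labels, with a division between the labels
$0$ and $1$. All exponents in $\varepsilon^{\pm O(1)}$ below are numerical and do not
depend on $\delta$. We call a quantity \emph{negligible} if it is at most
$\varepsilon^{-O(1)}L^2\ell^{-1/20}$. We take $\delta$ so small that negligible
quantities are at most $\varepsilon^5L^2$, and every $\varepsilon^{-O(1)}$ is at most
$\ell^{1/100}$. Call a function \emph{slow} if its derivatives of order $k\le2$ are at
most $\varepsilon^{-O(1)}L^{-k}$. Let $Z$ be the partition function of
$\langle\cdot\rangle^D$, and $Z[f]=Z\langle f\rangle^D$.

\begin{lemma}\label{lem:lower}
If $X\in\mathcal C_D$ has a slow gradient and $X_m\ge\varepsilon^{O(1)}$, then
$\E\log Z\ge-2LTe(1)-\cE(X)$, up to a negligible error.
\end{lemma}

\begin{proof}
Confine the bundle with labels in $(m,m+\ell]$ between the curves $X(m,\cdot)$ and
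$X(m+\ell,\cdot)$. This implies $x(0)\in\cA_0$. The channels are disjoint, so the
partition function factors. Subtract $X(m,y)$ from the paths of the bundle. The
Cameron--Martin exponent is $-\frac\ell4\int X_y^2\,dy$, plus a term which is at most
$\varepsilon^{-O(1)}\ell^2$ after integration by parts. Divide time into intervals of
length about $L^{1/2}$. On each, the width $\lambda\ell$ of the channel varies by
less than $1$, and $\lambda=X_m+O(\ell^{-1})$. At the junctions, restrict the paths
to a unit cube of well separated configurations, and apply Jensen's inequality and
Lemma~\ref{lem:bundle}(ii). The terms $\ell^{20}$ sum to at most
$\varepsilon^{-O(1)}L^{7/4}$. Summing over the bundles gives the claim.
\end{proof}

Let $g(P)=\min_\lambda(e(\lambda)+P\lambda)$. For functions $P>0$ and $q$ of $(m,y)$,
periodic in $m$, put
\[
 \mathcal L_{P,q}(x)=\iint_{|y|\le T}\bigl(q\,x_y-q^2+g(P)-P\,x_m-e(1)\bigr)\,dm\,dy,
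\]
where the first term is defined by integration by parts. Let $G_1$ be the event that
$|x(m,y)-m|\le T/\varepsilon$ everywhere.

\begin{lemma}\label{lem:upper}
If $P$ and $q$ are slow and $P\ge\varepsilon^{O(1)}$, then
$\E\log Z[e^{\mathcal L_{P,q}}\one_{G_1}]\le-2LTe(1)$, up to a negligible error.
\end{lemma}

\begin{proof}
Cut time into blocks of duration $t_0$ and gaps of duration $t_1$, beginning and
ending with a gap; the last gap absorbs the remainder. On $G_1$, with negligible
error, we may replace $q$ by a function $q_b(y)$ on each bundle $b$, and $P$ by a
constant on each block of each bundle. Discard the factor $e^{-\iint Px_m}\le1$
between the bundles and in the gaps. Then discard $G_1$, the pin, and the
constraints between bundles, but keep the width of each bundle below $L$. The
partition function is now at most a product over the bundles. The shear with
velocity $2q_b$ removes $q_b$, and produces the factor $\exp\{\ell\int q_b^2\}$,
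which cancels the term $-q^2$.

As in the proof of Lemma~\ref{lem:bundle}, switch off the noise in the gaps and end
layers, and bound the kernel across each gap, on the circle, by $\ell^{C\ell}$. It
remains to show that one block, with the weight $\exp\{-P\int(x_\ell-x_1)\,dy\}$, has
mean logarithm at most $-\ell t_0(g(P)-\varepsilon^{-O(1)}\ell^{-1/20})$. By
\eqref{eq:union}, we may discard the paths that move by more than $d_0$, and fix the
initial position $x_1$ and the initial width $\lambda\ell$ to within one unit. The
weight is then at most $e^{-Pt_0(\lambda\ell-3d_0)}$.

For $\lambda$ in the range of Lemma~\ref{lem:bundle}, part (i) of that lemma and
$e(\lambda)+P\lambda\ge g(P)$ give the bound. For smaller $\lambda$, use
$Y(\lambda)\le Y(\ell^{-1/100})$ and $e(\ell^{-1/100})\ge g(P)$. For larger $\lambda$,
we have $P\lambda\ge2g(P)$, and the mean of the block without the weight is at most
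$L^\ell$.
\end{proof}

\subsection{The coarse profile}

\begin{proof}[Proof of Proposition~\ref{prop:lln}]
Put $\eta=\varepsilon^5L$, $\eta'=\varepsilon^{20}L$ and $\beta=\eta/T$. The profile
$m+D|y|/T$ shows that $\cE_*\le LT$.

\textit{Regularization.} Extend a profile $x$ by $m+D$ for $|y|\ge T$. Using a smooth
even kernel on $[-1,1]$, let $x^\eta$ be its mollification in $m$ at scale $\eta$,
and $x^\circ$ the mollification of $x^\eta$ in $y$ at scale $\eta'$. Let $G_2$ be the
event that $|x^\eta(m,y)-x^\eta(m,0)|\le\eta$ for $m\in\Z$ and $|y|\le\eta'$. On
$G_1\cap G_2$, put
\[
 X^1=(1-\beta)x^\circ+\beta(m+D).
\]
It has a slow gradient, $X^1_m\ge\beta$, and it is flat for $|y|\ge T'=T+\eta'$. We
write $\cE(X^1)$ for its energy on $[-T',T']$. By monotonicity in $m$,
\begin{equation}\label{eq:sand}
 x(m-2\eta,0)-2\eta\le X^1(m,0)\le x(m+2\eta,0)+2\eta .
\end{equation}
Because of the pin, there is $|m_0|\le3\eta$ such that $d=X^1(m_0,0)$ satisfies
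$|d|\le2\eta$. Then
\[
 \mathcal Rx(m,y)=X^1(m+m_0,\,yT'/T)-d-(m_0-d)\,y^2/T^2
\]
lies in $\mathcal C_D$. By \eqref{eq:sand}, $\int|\mathcal Rx-x|(m,0)\,dm\le C\eta L$.
If $\cE(X^1)\le2LT$, the Cauchy--Schwarz inequality gives
$\cE(\mathcal Rx)\le\cE(X^1)+C\eta L$. So it suffices to show that, outside an event
of probability $e^{-L}$, the events $G_1$ and $G_2$ occur and
$\cE(X^1)\le\cE_*+\frac12\varepsilon^4L^2$.

\textit{The denominator.} Apply $\mathcal R$ to a function in $\mathcal C_D$ of energy
at most $\cE_*+1$. It satisfies $G_1$ and $G_2$ by the Cauchy--Schwarz inequality, and
passing to $X^1$ does not increase its energy, by convexity. Lemma~\ref{lem:lower}
gives $\E\log Z\ge-2LTe(1)-\cE_*-C\varepsilon^5L^2$. Changing $\gamma$ by a factor
$1\pm\theta$ has a negligible effect on Lemmas~\ref{lem:lower} and~\ref{lem:upper}.
For any event $G$, by \eqref{eq:RH},
\begin{equation}\label{eq:prob}
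 \E\langle\one_G\rangle^D\le\E\Bigl(\frac{Z[\one_G]}Z\Bigr)^{\theta/2}
 \le\exp\Bigl\{\frac\theta2\bigl(\E\log Z^{(1-\theta)\gamma}[\one_G]-\E\log Z^{(1+\theta)\gamma}\bigr)\Bigr\}.
\end{equation}

\textit{The events $G_1$ and $G_2$.} The mean of $Z[\one_G]$ is at most the
probability of $G$ for independent Brownian bridges. If $G_1$ fails for paths in
$\cA$, the center of mass moves by $T/2\varepsilon$, which has probability at most
$e^{-cLT/\varepsilon^2}$. The event $G_2$ fails with probability at most
$CLe^{-c\eta^3/\eta'}$, and $\eta^3/\eta'=LT/\varepsilon^2$. By \eqref{eq:prob}, both
failures have probability less than $e^{-L^2}$.

\textit{The energy.} Take $q=\frac12X^1_y$ and $P=-e'(X^1_m)$. Since
$g(P)-P\le e(1)$,
\[
 \tfrac14(X^1_y)^2+e(X_m^1)-e(1)\le(1-\beta)\bigl(q\,x^\circ_y-q^2+g(P)-P\,x^\circ_m-e(1)\bigr).
\]
Integrate over all $y\in\R$, and move the mollifier from $x$ onto $q$ and $P$. By
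Jensen's inequality, we may also mollify $q$ and $P$ in the concave terms $-q^2$ and
$g(P)$. The resulting integrand is nonpositive for $|y|>T$. Hence
$\cE(X^1)\le\mathcal L_{P^\circ,q^\circ}(x)$.

The functions $P^\circ$ and $q^\circ$ are slow, and $P^\circ\ge\varepsilon^{O(1)}$.
The set of such pairs has a deterministic net of cardinality
$\exp\{\varepsilon^{-O(1)}\}$ which approximates $\mathcal L$ to within
$\varepsilon^5L^2$ on $G_1$. So if $\cE(X^1)>\cE_*+\frac12\varepsilon^4L^2$, then
$\mathcal L_{P,q}(x)>\cE_*+\frac13\varepsilon^4L^2$ for a pair in the net. For each
pair, Lemma~\ref{lem:upper} and \eqref{eq:prob} bound the probability of this event,
intersected with $G_1$, by $\exp\{-\theta\varepsilon^4L^2/8\}$. Summing over the net
completes the proof.
\end{proof}

\end{document}
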